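\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\def\Q{\mathbb Q}\def\C{\mathbb C}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cV{\mathcal V}\def\cG{\mathcal G}
\def\tb{{\rm tb}}\def\Br{{\rm Br}}\def\Tr{{\rm Tr}}\def\gr{{\rm gr}}
\def\Hom{{\rm Hom}}\def\Span{{\rm span}}\def\HHH{{\rm HHH}}\def\ep{\varepsilon}

\title{The Bennequin Number, HOMFLY Homology, and Augmentation Varieties of a Legendrian Link:\\ Rutherford's Identities in Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every oriented Legendrian link in $\mathbb R^3$, we identify HOMFLY homology in the $a$-degree singled out by the Bennequin number with the weight-graded cohomology of the 2-graded augmentation variety. In particular, the homological bound on the Bennequin number is sharp exactly when there is an oriented ruling. Applying this to an antiparallel double, we realize the ungraded ruling polynomial, and so the extreme coefficient of the Kauffman polynomial, as the graded trace of an involution on HOMFLY homology.
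\end{abstract}

\section{Introduction}

The Kauffman polynomial $F_K$ and the HOMFLY polynomial $P_K$ both limit the Thurston--Bennequin number of a Legendrian link $K$:
$$\tb(K)<-\deg_aF_K,\qquad \tb(K)+|r(K)|<-\deg_aP_K$$
(see \cite{FT}). Rutherford \cite{Ru}, whose conventions we use, determined what happens at the threshold. Let $B_K(z)$ and $Q_K(z)$ be the coefficients of $a^{-\tb(K)-1}$ in $F_K$ and $P_K$. He proved that they are the ungraded and the oriented ruling polynomial:
\begin{equation}\label{ru} R_K=B_K,\qquad OR_K=Q_K.\end{equation}
These identities have been extended to solid tori \cite{LaR} and to colored polynomials \cite{LeR,MR}. Both sides have also acquired more structure.

1. Ruling polynomials count the points of augmentation varieties over finite fields \cite{HR}. The cohomology of these varieties, with its weight filtration, is a finer invariant \cite{Su}.

2. The polynomial $P_K$ is the Euler characteristic of the triply graded homology $\HHH(K)$ of Khovanov and Rozansky \cite{KR,Kh}. This gives the stronger estimate $\tb(K)+|r(K)|<-\deg_a\HHH(K)$ of Wu \cite{Wu}.

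Shende, Treumann and Zaslow \cite{STZ} began to compare these two refinements, for closures of positive braids. Building on Webster and Williamson \cite{WW}, the extreme $a$-degree of $\HHH$ was identified with the cohomology of a variety by Galashin and Lam \cite{GL} for Richardson links, and by Trinh \cite{Tr} for positive braids. See \cite{CGGS} for the relation of such varieties to augmentations. In these cases the variety is read directly from a braid. We know of no earlier comparison for a general front.

Our main result, Theorem 3.1, is the comparison for all Legendrian links: the part of $\HHH(K)$ in $a$-degree $-\tb(K)-1$ is the weight-graded equivariant cohomology, with compact supports, of the 2-graded augmentation variety. Its Euler characteristic is the second identity in (\ref{ru}). It follows that the homological estimate is sharp if and only if $K$ has an oriented ruling. For a knot, it also follows that the weight-graded Betti numbers of the augmentation variety depend, up to a shift, only on the smooth type and $\tb$. This is a cohomological, 2-graded version of a conjecture of Ng \cite{Ng}.

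Theorem 4.1 lifts the first identity in (\ref{ru}). It realizes $R_K$, and hence by (\ref{ru}) also $B_K$, as the graded trace of an involution on the HOMFLY homology of a double of $K$. Modulo 2 this is the extreme term of Rudolph's congruence \cite{Rud}. The use of an involution is in the spirit of \cite{BER}. This result is less complete than the first: the bigraded space is a topological invariant of the framed link, but we do not prove that the eigenspaces of the involution are. We also leave open whether the cohomology of the ungraded augmentation variety is determined by the smooth type and $\tb$.

The proof scans a front from left to right and compares two sheaves, one computing link homology and one counting flags. The description of tangles by complexes with flags is close to Haiden's \cite{Ha}. We use partial traces and the full twist as in \cite{GHMN}. The relation between the full twist and the unipotent variety is due to Bezrukavnikov and Tolmachov \cite{BT}.

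\section{Preliminaries and Definitions}

\subsection{Rulings and augmentation varieties}

All fronts are {\sl plat}: the $n$ left cusps lie on one vertical line, the right cusps on another, and the $c$ crossings have distinct $x$-coordinates. Every Legendrian link has such a front. As in \cite{Ru}, $R_K=\sum_\rho z^{s(\rho)-n+1}$, where $\rho$ runs over normal rulings and $s(\rho)$ counts switches. The sum over {\sl oriented} rulings, those with only positive switches, is $OR_K$.

Orient $K$. Label a strand $+$ if it runs to the right and $-$ otherwise. A crossing is positive when its two labels agree. Let $\ep_t$, for $0\le t\le c$, be the vertical arrangement of labels after $t$ crossings. In each arrangement we number the strands $+_1,\dots,+_n$ and $-_1,\dots,-_n$ from the bottom.

Let $V=V_+\oplus V_-$ be the complex vector space with a basis indexed by the strands of $\ep_0$. Let $d$ send the upper strand of each left cusp to the lower one, and kill the lower ones. Interleaving a pair $F=(F^+,F^-)$ of complete flags in $V_+$ and $V_-$ according to $\ep$ gives a complete flag in $V$. We call $F$ {\sl $\ep$-compatible} if $d$ preserves that flag. Let $\cV(K)$ be the variety of sequences $F(0),\dots,F(c)$ such that

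(i) $F(0)$ is the coordinate pair, and $F(t)$ is $\ep_t$-compatible;

(ii) at a crossing of $\pm_i$ with $\pm_{i+1}$ the subspace $F^\pm_i$ changes and nothing else does, while at a negative crossing nothing changes;

(iii) at each right cusp, $d$ induces a nonzero map from the graded line of the upper strand to that of the lower.

These are the A-form Morse complex sequences of \cite[Section 5]{HR}, written with flags. Thus $\cV(K)$ is the variety of 2-graded augmentations of the Chekanov--Eliashberg algebra, with a base point at each right cusp. The torus $\T=(\C^*)^n$ acts by rescaling the two basis vectors of each left cusp together. For a knot, the variety $\cV'(K)$ of \cite{HR}, which uses one base point, is obtained by normalizing all but one of the maps in (iii). The scalars act trivially, and $\cV(K)\cong\cV'(K)\times\T/\C^*$.

With $f:[\cV/\T]\to B\T$ the projection, put $H^*_{\T,c}(\cV)=H^*(B\T,f_!\Q)$. It carries a weight filtration $W$, and it vanishes only when $\cV$ is empty.

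An exact complex $(V,d)$ with a pair of flags has an adapted basis in which $d$ sends each basis vector to another one or to zero. (Apply the Bruhat decomposition to the two flags induced on each of $dV_+$ and $dV_-$.) So it is classified by a {\sl directed matching} $\omega$, a set of $n$ disjoint arrows joining the symbols $+_i$ to the symbols $-_j$. An arrow is {\sl forward} if it goes from $+$ to $-$, and {\sl backward} otherwise. The pair is $\ep$-compatible exactly when every arrow points down in $\ep$. Let $\Omega_\ep$ be the set of such $\omega$.

At a positive crossing the possible new flags form an affine line. If the two arrows ending there are interlaced, every point of the line exchanges their ends (a {\sl return}). Otherwise one point exchanges them (a {\sl departure}) and the remaining $\C^*$ does not (a switch). Hence, as in \cite{HR}, $\cV(K)$ is stratified by the oriented rulings. Each stratum is an iterated fibration, with a fibre $\C^*$ for each switch and $\C$ for each positive return.

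\subsection{HOMFLY homology}

Let $\mathsf R=\Q[x_1,\dots,x_N]$ with $\deg x_i=2$, and $\mathsf B_i=\mathsf R\otimes_{\mathsf R^{s_i}}\mathsf R$. The Rouquier complex $\mathsf F(b)$ of a braid $b\in\Br_N$ is the tensor product of the complexes
$$\mathsf F(\sigma_i)=[\mathsf B_i\to\mathsf R],\qquad \mathsf F(\sigma_i^{-1})=[\mathsf R\to\mathsf B_i(2)].$$
Here $\mathsf B_i$ is in homological degree 0, and $(2)$ lowers degrees by 2. Let $E^{h,p}(b)$ be the degree $2p$ part of $H^h\Hom(\mathsf R,\mathsf F(b))$, where $\Hom$ is taken in bimodules.

Using every ${\rm Ext}^j$ in place of $\Hom$ gives the unreduced homology $\HHH(L)$ of the closure $L$ of $b$. It is a link invariant after a shift depending on $N$ and the exponent sum $e(b)$ \cite{KR,Kh,Wu}, and it is unchanged by reversing all orientations. The term ${\rm Ext}^j$ lies in $a$-degree $N-e(b)-1-2j$.

Write $\cE_\tau(L)$ for the part of $\HHH(L)$ in $a$-degree $-\tau-1$. It is zero if some braid for $L$ has $e(b)-N>\tau$. A positive stabilization raises $h$ by one, so its invariant bigrading is
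$$\cE^{h,p}_\tau(L)=E^{h+N,p}(b)\qquad\mbox{whenever } e(b)-N=\tau.$$
In that case $\sum(-1)^hq^p\dim\cE_\tau^{h,p}$ is $q^{\tau/2}z^{-1}$ times the coefficient of $a^{-\tau-1}$ in $P_L$, at $z=q^{1/2}-q^{-1/2}$. For a knot, $\cE_\tau\cong\bar\cE_\tau\otimes\Q[x]$, where $\bar\cE_\tau$ is the corresponding part of the reduced homology and $x$ has bidegree $(0,1)$ \cite{Ra}.

\subsection{The Hecke category}

We write $D(Y)$ for the bounded derived category of mixed Hodge modules on a stack $Y$ \cite{Tu}, and $\{1\}$ for the shift $[2](1)$. The {\sl span} of a set of objects is the triangulated subcategory generated by their tensor products with mixed Hodge structures. If $Y$ has finitely many points, all with connected stabilizers, then $D(Y)$ is spanned by the $!$-extensions of the constant sheaves on the points, and also by the $*$-extensions.

Let $\mathcal B$ be the flag variety of $\C^n$, and $\cH_n=D([\mathcal B\times\mathcal B/GL_n])$. Convolution is written as juxtaposition and has unit $\delta$. For $w\in S_n$ let $j_w$ be the inclusion of the corresponding orbit, and $T_w=j_{w!}\Q$. The $T_{s_i}$ are invertible and satisfy the braid relations, so each braid $b$ gives an object $T_b$. The positive permutation braid of $w$ gives $T_w$, and the negative one gives $\nabla_w=T_{w^{-1}}^{-1}=j_{w*}\Q\{\ell(w)\}$. For a simple reflection $s$,
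\begin{equation}\label{quad}T_wT_s^{\pm1}\in\Span(T_w,T_{ws}),\qquad\nabla_w\nabla_s\in\Span(\nabla_w,\nabla_{ws}).\end{equation}
The longest permutation is $w_0$, so $T_{w_0}^2$ is the full twist. Parabolic induction is denoted $X\sqcup Y$, with $X$ on the lower strands.

We read braids from the first flag (the $+$ side) to the second (the $-$ side). In $\sigma_i$, the strand going from $i$ to $i+1$ passes over the other. Put $\gamma_i=\sigma_i\cdots\sigma_{n-1}\in\Br_n$. For $y\in\Br_{n-1}$, the braid $\gamma_iy\gamma_j^{-1}$ is $y$ with an {\sl overstrand} from $i$ to $j$ added.

Let $\E(X)=\Hom^*(\delta,X)$, a graded mixed Hodge structure. The next lemma is known \cite{WW,GL}; we recall the proof to fix the gradings.

\begin{lemma}
$\E(T_b)$ has only even weights, and $\gr^W_{2p}\E^{h+2p}(T_b)\cong E^{h,p}(b)$.
\end{lemma}

\paragraph{Proof.} Let $\mathcal C_s$ be the constant sheaf on the closure of the orbit of $s$. Then $T_s$ is the fibre of $\mathcal C_s\to\delta$, and $T_s^{-1}$ is the cone of $\delta\to\mathcal C_s\{1\}$. So $T_b$ is filtered by Bott--Samelson sheaves. By Soergel's theorem \cite{So}, equivariant cohomology is monoidal and fully faithful on these. The resulting spectral sequence for $\E(T_b)$ therefore has first page $\Hom(\mathsf R,\mathsf F(b))$. The fibres of Bott--Samelson maps are paved by affine spaces, so the part of internal degree $2p$ is pure of weight $2p$. Hence the higher differentials vanish. \hfill$\square$

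\medskip
For $n<N$, the {\sl partial trace} $\Tr_n$ on $\cH_N$ is the right adjoint of $X\mapsto X\sqcup\delta$. It is $!$-restriction to the pairs of flags that agree in dimensions $\ge n$, followed by direct image. We allow its values to be only bounded below. It preserves $\E$, is transitive, and commutes with convolution by $\cH_n$ on either side.

The $!$-restriction of $T_s^{-1}$ to the diagonal is zero. That of $T_s$ is the direct image of $\Q[-1]$ from the classifying space of the kernel of the root. Therefore
\begin{equation}\label{markov}
\Tr_n(T_{\sigma_n})=\delta[-1]\ \mbox{ if }N=n+1,\qquad \Tr_n(T_b)=0\ \mbox{ if } b\in\Br_l\,\sigma_l^{-1}\Br_l,\ l\ge n.
\end{equation}
Let $Y\mapsto\widetilde Y$ add an overstrand from $n+1$ to $n+1$. That is, for $Y\in\cH_N$, conjugate $Y\sqcup\delta$ by $\sigma_{n+1}\cdots\sigma_N$. We use the same notation for braids.

\begin{lemma} $\Tr_{n+1}(\widetilde Y)\cong\Tr_n(Y)\sqcup\delta$. \end{lemma}

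\paragraph{Proof.} Adding the overstrand to the counit $\Tr_n(Y)\sqcup\delta\to Y$ gives, by adjunction, a natural map from the right side to the left. We check it on $Y=\nabla_w$. If $w\in S_n$, both sides are $\nabla_w$ tensored with the polynomial ring of the $N-n$ closed strands, and the map is an isomorphism. Otherwise the braid lies in $\Br_l\sigma_l^{-1}\Br_l$ for some $l\ge n$. Now $\widetilde\sigma_i$ equals $\sigma_i$, $\sigma_n^{-1}\sigma_{n+1}\sigma_n$ or $\sigma_{i+1}$, according as $i<n$, $i=n$ or $i>n$. So the new braid lies in $\Br_{l+1}\sigma_{l+1}^{-1}\Br_{l+1}$, and both sides vanish by (\ref{markov}). \hfill$\square$

\section{Main result}

\begin{theorem}
Let $K$ be any oriented Legendrian link, given by a plat front with $n$ left cusps and $2\nu$ negative crossings. Then $H^*_{\T,c}(\cV(K))$ has only even weights, and
$$\gr^W_{2p}H^i_{\T,c}(\cV(K))\cong\cE_{\tb(K)}^{\,i-2p-n,\ p-\nu}(K).$$
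If the number of negative crossings is odd, both $\cV(K)$ and $\cE_{\tb(K)}(K)$ are trivial, that is, empty and zero.
\end{theorem}

We express each side as a composite of functors, one for each crossing. We then construct a functor $\Psi$ that intertwines the two composites, up to objects which are killed at the right cusps.

\subsection{From a front to a braid}

The map $j_{s!}\Q\to j_{s*}\Q$ has its cone on the diagonal. Multiplying by $T_s^{-1}$ gives a map $\delta\to T_s^{-2}\{-1\}$ with cone in $\Span(T_s^{-1})$. For $X\in\cH_n$ put
$$C(X)=\Tr_n\big(T_{\sigma_n}^{-2}(X\sqcup\delta)T_{\sigma_n}\big)[1]\{-1\},\qquad
C_{ij}(X)=T_{\gamma_i}\,C(T_{\gamma_i}^{-1}XT_{\gamma_j})\,T_{\gamma_j}^{-1}.$$
By (\ref{markov}), the map above induces natural maps $\eta:X\to C(X)$ and $\eta:X\to C_{ij}(X)$. Call $b\in\Br_n$ {\sl $(i,j)$-negative} if $\gamma_i^{-1}b\gamma_j\in\Br_{n-1}\sigma_{n-1}^{-1}\Br_{n-1}$. Then:

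(C1) If $b$ has an overstrand from $i$ to $j$, then $C_{ij}(T_b)=0$.

(C2) If $b$ is $(i,j)$-negative, then $\eta:T_b\to C_{ij}(T_b)$ is an isomorphism.

\noindent Both follow from (\ref{markov}). For (C1), $\sigma_n^{-2}y\sigma_n=y\sigma_n^{-1}$ when $y\in\Br_{n-1}$. For (C2), the cone of $\eta$ vanishes because $\sigma_n^{-1}\sigma_{n-1}^{-1}\sigma_n=\sigma_{n-1}\sigma_n^{-1}\sigma_{n-1}^{-1}$. In particular $C$ sends each $\nabla_w$ to itself or to zero, so it preserves boundedness.

Call a negative crossing {\sl easy} if its $-$ strand is in front, that is, descends. Otherwise call it {\sl hard}. Let $k$ and $k'$ be the numbers of left and of right cusps whose upper strand is $+$. Counting the pairs with a $+$ above a $-$ shows that $\#\mbox{easy}-\#\mbox{hard}=k'-k$. Define $X_0=\delta\in\cH_n$ and
$$X_t=\begin{cases}T_{\sigma_i}X_{t-1}&\mbox{at a crossing of $+_i$ and $+_{i+1}$},\\
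X_{t-1}T_{\sigma_j}&\mbox{at a crossing of $-_j$ and $-_{j+1}$},\\
X_{t-1}&\mbox{at an easy crossing},\\
C_{ij}(X_{t-1})&\mbox{at a hard crossing of $+_i$ and $-_j$}.\end{cases}$$

\begin{lemma}
Let $g$ be the number of hard crossings. Then $K$ is the closure of a braid $b$ on $N=n+g$ strands, with $e(b)-N=\tb(K)+k'-k$ and $\E(X_c)\cong\E(T_b)[g]\{-g\}$.
\end{lemma}

\paragraph{Proof.} Keeping the diagram fixed, push the $+$ strands back to the plane $y=1$ and the $-$ strands forward to $y=-1$, except near cusps and hard crossings. Look from $x=+\infty$ at the part of the link up to the $t$-th crossing, and bend the two sets of ends to opposite sides. We see a tangle $Z_t$ with $n$ ends on each side, in which later parts lie over earlier ones.

The left cusps form the identity braid. A positive crossing adds a generator on the $+$ side or on the $-$ side, and an easy crossing does nothing. The right cusps form the braid closure.

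A hard crossing differs from an easy one by a crossing change. It therefore clasps the ends $+_i$ and $-_j$ negatively, along an untwisted band lying over $Z_{t-1}$. Multiplying by $\gamma_i^{-1}$ and $\gamma_j$ brings both ends to position $n$, and the band to the upper edge. Regard the band as a finger of the $-$ end, and turn its tip over. The clasp becomes $\sigma_n^{-2}$ and the finger acquires one positive crossing. So when $i=j=n$, the tangle $Z_t$ is $\sigma_n^{-2}(Z_{t-1}\sqcup1)\sigma_n$ with its last strand closed.

By induction, $Z_t$ is obtained from a braid $b_t$ by closing all positions above $n$. At a hard crossing we take
$$b_t=\gamma_i\,\sigma_n^{-2}\,\widetilde{(\gamma_i^{-1}b_{t-1}\gamma_j)}\,\sigma_n\,\gamma_j^{-1}.$$
By Lemma 2.2, $X_t$ is $\Tr_n(T_{b_t})$, shifted by $[1]\{-1\}$ for each hard crossing so far. Put $b=b_c$. A positive crossing adds 1 to $e-N$ and a hard crossing subtracts 2, while $\tb(K)=\#\mbox{positive}-\#\mbox{easy}-\#\mbox{hard}-n$. This gives the value of $e(b)-N$. \hfill$\square$

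\subsection{From complexes with flags to braids}

For $0\le k\le n$ put $m=n-k$. Let $Y_k$ be the stack of exact complexes $(V,d)$ with a pair of flags, where $\dim V_\pm=n$ and $\dim dV_+=k$. Its points are the directed matchings $\omega$ with $k$ forward arrows. Each stabilizer is an extension of $\T$ by a unipotent group. Let $\Delta_\omega\in D(Y_k)$ be the $!$-extension of the constant sheaf on $\omega$. The category $\cH_n$ acts on the left through $F^+$ and on the right through $F^-$.

For a $k$-element set $I$, let $u_I$ be the positive permutation braid carrying the positions $I$ to the top $k$ positions, preserving the order within $I$ and within its complement. For $X\in\cH_k$ and $Y\in\cH_m$, define
$$L_{I,J}(X,Y)=T_{u_I}(Y\sqcup X)T_{u_J}^{-1}.$$
On braids, this lays $X$, running from $I$ to $J$, over $Y$.

Suppose that the forward arrows of $\omega$ join $I$ to $J$ by $w\in S_k$, and that the backward arrows, read from the $+$ side, give $v\in S_m$. Let $b(\omega)$ be the braid with
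$$T_{b(\omega)}=L_{I,J}(T_w,\,T_{w_0}^{-2}T_v).$$
Thus the backward strands lie underneath and make one negative full twist among themselves.

To produce this twist geometrically we need an equivariant version of a result of \cite{BT}. The use of perversity in the proof follows \cite{BFO}. For a conjugation equivariant complex $\mathcal A$ on $GL_k$, let $\Theta(\mathcal A)\in\cH_k$ be the $!$-direct image of $\mathcal A\boxtimes\Q$ under $(g,F)\mapsto(F,gF)$.

\begin{lemma} If $\mathcal U\subset GL_k$ is the unipotent variety, then $\Theta(\Q_{\mathcal U})\cong T_{w_0}^2$. \end{lemma}

\paragraph{Proof.} Put $\ell_0=\ell(w_0)$. For a set $\Sigma$ of simple reflections, consider the pairs $(\mathsf P,u)$, with $\mathsf P$ a parabolic subgroup of type $\Sigma$ and $u$ in its unipotent radical. Let $\mathcal S_\Sigma$ be the direct image to $GL_k$ of their constant sheaf, shifted by $\{\dim GL_k/\mathsf P\}$.

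By Springer theory \cite{BM}, $\mathcal S_\Sigma$ is a sum of simple objects ${\rm IC}_\lambda$. The multiplicity of ${\rm IC}_\lambda$ is that of $\lambda$ in the representation of $S_k$ induced from the sign of $\langle\Sigma\rangle$, and ${\rm IC}_{\rm triv}=\Q_{\mathcal U}\{\ell_0\}$. Consequently $\mathcal S_\emptyset={\rm IC}_{\rm triv}\oplus\mathcal S'$, where each simple summand of $\mathcal S'$ occurs in some $\mathcal S_{\{s\}}$. Also $[{\rm IC}_{\rm triv}]=\sum_\Sigma(-1)^{|\Sigma|}[\mathcal S_\Sigma]$ in the Grothendieck group.

Stratify the triples $(F,\mathsf P,u)$ by the relative position of $F$ and $\mathsf P$, which is a minimal coset representative $w$. Among the flags whose stabilizer lies in $\mathsf P$, exactly one, $F'$, is in position $w$ from $F$. As $u$ varies, $uF$ runs through the flags in position $w^{-1}$ from $F'$, with fibres affine spaces of dimension $\dim GL_k/\mathsf P-\ell(w)$. So this stratum contributes $T_wT_{w^{-1}}\{\ell(w)\}$ to $\Theta(\mathcal S_\Sigma)$.

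Put $\Theta'(\mathcal A)=\Theta(\mathcal A)T_{w_0}^{-1}[-\ell_0](-\ell_0)$. Then $\Theta'(\mathcal S_\Sigma)$ is an iterated extension of the objects
$$M_w=\big(j_{w!}\Q[\ell(w)]\big)\big(j_{w^{-1}w_0\,*}\Q[\ell_0-\ell(w)]\big),$$
one for each minimal representative $w$. Normalize so that $\delta$ is perverse of weight 0. Convolution with the first factor is left $t$-exact and with the second right $t$-exact, by Artin vanishing. Hence $M_w$ is perverse. Since $j_{s!}\Q[1]$ has weights $0,1$ and $j_{s*}\Q[1]$ has weights $1,2$, the object $M_w$ has weights $\ge\ell_0-\ell(w)$. As $w_0$ is a minimal representative only for $\Sigma=\emptyset$, the object $\Theta'(\mathcal S')$ has weights $\ge1$.

The open stratum gives a subobject $M_{w_0}=T_{w_0}[\ell_0]$ of $\Theta'(\mathcal S_\emptyset)$. Its socle is $\delta$ \cite[Section 2.1]{BBM}, of weight 0, and so maps to zero in $\Theta'(\mathcal S')$. Hence $M_{w_0}$ embeds in $\Theta'({\rm IC}_{\rm triv})$. In the alternating sum over $\Sigma$ every $[M_w]$ cancels except $[M_{w_0}]$. The two perverse objects thus have the same class, and the embedding is an isomorphism. Undoing the shifts gives the lemma. \hfill$\square$

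\begin{lemma}
There is a triangulated functor $\Psi:D(Y_k)\to\cH_n$ with $\Psi(\Delta_\omega)\cong T_{b(\omega)}$. It commutes, on objects, with convolution by $T_{\sigma_i}$ on either side. It also commutes with tensoring by complexes pulled back from $B\T$ through the graded lines of $F^-$.
\end{lemma}

\paragraph{Proof.} Consider the stack of the following data: a space $U=A\oplus A'$ with $\dim A=k$ and $\dim A'=m$, a unipotent automorphism $u$ of $A$, and two flags $F^\pm$ in $U$. It has a map $\alpha$ to $Y_k$: take $V_+=V_-=U$, with $d=u\oplus0$ on $V_+$ and $d=0\oplus1$ on $V_-$. Let $\beta$ forget everything except $U$ and the flags. Define
$$\Psi=T_{w_0}^{-2}\,\beta_!\alpha^*.$$
The compatibilities follow from base change, the projection formula, and the centrality of the full twist.

Let $\omega_*$ be the closed point of $Y_k$, where $F^+_m=dV_-$, $F^-_k=dV_+$, and $d$ matches the induced flags. Over $\omega_*$ we have $A'=F^+_m$ and $A=F^-_k$. The two flags induced on $A'$ agree, and $u$ carries one of the flags induced on $A$ to the other. Therefore
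$$\beta_!\alpha^*\Delta_{\omega_*}=T_\pi\,(\Theta(\Q_{\mathcal U})\sqcup\delta),$$
where $\pi$ carries the bottom $m$ positions past the top $k$. The full twist on $n$ strands is the product of the two positive block crossings and the full twists of the two blocks. So Lemma 3.2 gives $\Psi(\Delta_{\omega_*})\cong T_{b(\omega_*)}$.

For general $\omega$, let $x$ be the positive permutation braid carrying the $-$ ends of the arrows of $\omega_*$ to those of $\omega$, after the $+$ ends have been matched by $u_I$. Given a pair $F$ of type $\omega$, exactly one pair of type $\omega_*$ has its $+$ flag in position $u_I$ from $F^+$. Its $-$ flag is in position $x$ relative to $F^-$, and conversely these two relative positions force $F$ to have type $\omega$. Hence $\Delta_\omega=T_{u_I}\Delta_{\omega_*}T_x$. Also $b(\omega)=u_I\,b(\omega_*)\,x$, since in all three factors the forward strands pass over the backward ones. \hfill$\square$

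\subsection{Negative crossings and cusps}

Let $\cK^k_\ep\subset\cH_n$ be the span of the $T_{b(\omega)}$, where $\omega\in\Omega_\ep$ has at least $k$ forward arrows. Call a strand of a braid {\sl falling} if its $+$ end lies above its $-$ end in $\ep$.

If two crossing strands are both falling, so are the two strands obtained by uncrossing them. The same holds for two strands that are both not falling. So, for fixed sets of ends, ``all strands fall'' is inherited downward in the Bruhat order, and ``some strand falls'' is inherited upward.

\begin{lemma}
{\rm(a)} If $b$ is obtained from some braid by adding $k$ falling overstrands one after another, then $T_b\in\cK^k_\ep$.

{\rm(b)} Let $w\in S_k$ give falling strands from $I$ to $J$, and let $v\in S_m$ give at least one falling strand between the remaining ends. Then $L_{I,J}(T_w,\nabla_v)$ and $L_{I,J}(T_w,T_{w_0}^{-2}T_v)$ lie in $\cK_\ep^{k+1}$.
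\end{lemma}

\paragraph{Proof.} We use descending induction on $k$. Statement (a) is vacuous for $k=n+1$.

Assume (a) for $k+1$. In $\nabla_v$ take the falling strand with the highest $+$ end. A strand passing over it would have a higher $+$ end and a lower $-$ end, and so would be falling too. Thus it is an overstrand of $\nabla_v$. The positive permutation braid of $w$ is also built from successive overstrands, so (a) applies to $L_{I,J}(T_w,\nabla_v)$. Next, by (\ref{quad}),
$$T_{w_0}^{-2}T_v=\nabla_{w_0}\nabla_{w_0v}\in\Span(\nabla_{v'}:v'\ge v),$$
and each such $v'$ has a falling strand. This proves (b) for $k$.

For (a), write $T_b=L_{I,J}(T_x,T_y)$, where $x$ consists of the $k$ overstrands. These can be drawn straight, so $x$ is a reduced word with signs attached. By (\ref{quad}), $T_x$ is in the span of objects $T_w$ with all strands falling. The objects $T_{w_0}^{-2}T_v$ span $\cH_m$. So it suffices to treat $T_{b(\omega)}$, where $\omega$ has $k$ forward arrows, all pointing down. Either $\omega\in\Omega_\ep$, or (b) applies. \hfill$\square$

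\begin{lemma}
Suppose that $+_i$ lies directly above $-_j$ in $\ep$, and let $\omega\in\Omega_\ep$. If $\omega$ joins $+_i$ to $-_j$, then $C_{ij}(T_{b(\omega)})=0$. Otherwise $\eta:T_{b(\omega)}\to C_{ij}(T_{b(\omega)})$ is an isomorphism.
\end{lemma}

\paragraph{Proof.} In the first case the arrow is forward. A strand passing over it would be a forward arrow from some $+_{i'}$ with $i'<i$ to some $-_{j'}$ with $j'>j$, and this would point up. So (C1) applies.

In the second case we show that $b(\omega)$ is $(i,j)$-negative, and apply (C2). Call $+_i$ and $-_j$ the {\sl marked ends}. The braid relations give
\begin{equation}\label{gam}\gamma_p^{-1}\gamma_{p'}=\sigma_{p'-1}\cdots\sigma_{n-2}\,\gamma_p^{-1}\in\Br_{n-1}\sigma_{n-1}^{-1}\Br_{n-1}\qquad(p<p').\end{equation}
We use four rules, valid for any number of strands.

1. {\sl Negativity is unaffected by braiding, on either side, the ends below the marked end or the ends above it.} Indeed, conjugation by $\gamma_i$ takes $\sigma_l$ into $\Br_{n-1}$ when $l\ne i-1,i$.

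2. {\sl A braid with an overstrand from $i$ to $j'<j$, or from $i'>i$ to $j$, is negative.} This follows from (\ref{gam}).

3. {\sl If $j<i$, the negative full twist is negative.} The twist is central, and $\gamma_i^{-1}\gamma_j\in\Br_{n-1}\sigma_{n-1}\Br_{n-1}$ by (\ref{gam}). The positive full twist lies in $\Br_{n-1}\sigma_{n-1}\Br_{n-1}\sigma_{n-1}$, so $\sigma_{n-1}$ times its inverse lies in $\Br_{n-1}\sigma_{n-1}^{-1}\Br_{n-1}$.

4. {\sl Adding an overstrand preserves negativity, unless it starts below the marked $+$ end and finishes above the marked $-$ end.} By rule 1 we may assume that it runs from bottom to bottom, from top to top, or from top to bottom. The first case is clear. In the other two, let the old braid, with its marked ends moved to the top, be $y_1\sigma_{n-2}^{-1}y_2$ with $y_1,y_2\in\Br_{n-2}$. The new braid, with its marked ends moved to the top, is respectively
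$$y_1\,\sigma_{n-1}^{-1}\sigma_{n-2}^{-1}\sigma_{n-1}\,y_2\qquad\mbox{or}\qquad y_1\,\sigma_{n-1}^{-1}\sigma_{n-2}^{-1}\sigma_{n-1}^{-1}\,y_2\,\sigma_{n-2}^{-1}\cdots\sigma_1^{-1}.$$
In each case one braid relation leaves a single $\sigma_{n-1}^{-1}$.

Now every forward strand of $b(\omega)$ with $+$ end $\le i$ has $-$ end $<j$. Every backward strand with $+$ end $\ge i$ has $-$ end $>j$. Build $b(\omega)$ from its backward strands by adding the forward ones as successive overstrands. Rule 4 applies to each addition, so it suffices to have a negative braid at the first stage where both marked ends are present.

If one of the marked ends is on a forward strand, rule 2 gives this. Otherwise, let the marked ends have positions $p$ on the $+$ side and $p'$ on the $-$ side among the backward strands. Every strand of $v$ ending at a position $\le p'$ starts at a position $<p$. Hence $p'<p$, and the positive permutation braid of $v$ factors as $y_1y_2$, where $y_1$ involves only positions $<p$ and $y_2$ only positions $>p'$. Rules 1 and 3 finish the proof. \hfill$\square$

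\begin{lemma}
Let $\ep$ consist of $n$ consecutive pairs of opposite signs, $k$ of them with $+$ on top. Let $\omega_\ep\in\Omega_\ep$ join each $+_i$ to $-_i$.

{\rm(a)} There is a map $\delta\to T_{b(\omega_\ep)}\{-\binom m2\}$ with cone in $\cK_\ep^{k+1}$.

{\rm(b)} $\E(T_{b(\omega)})=0$ for every $\omega\in\Omega_\ep$, other than $\omega_\ep$, with at least $k$ forward arrows. In particular $\E$ vanishes on $\cK_\ep^{k+1}$.
\end{lemma}

\paragraph{Proof.} (a) In $\cH_m$, multiply the map $j_{w_0!}\Q\to j_{w_0*}\Q$ by $T_{w_0}^{-1}$. This gives $\delta\to T_{w_0}^{-2}\{-\binom m2\}$. It becomes an isomorphism under $\E$, because the original map is an isomorphism on the open orbit. So the $!$-restriction of its cone to the diagonal vanishes, and the cone lies in $\Span(\nabla_v:v\ne1)$. Every $v\neq1$ lowers some index, and so has a falling strand. Apply $L_{I,I}(\delta,-)$, where $I$ indexes the $k$ pairs, and use Lemma 3.4(b).

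(b) A forward arrow from $+_i$ to $-_j$ has $j\le i$, and equality is possible only in the $k$ pairs with $+$ on top. A backward arrow has $j\ge i$. Let the forward arrows join $I$ to $J$. If $I=J$, these inequalities force $\omega=\omega_\ep$. Otherwise the sum of $J$ is less than the sum of $I$, so $\ell(u_J)>\ell(u_I)$. We have
$$\E(T_{b(\omega)})=\Hom^*\big(T_{u_J},\,T_{u_I}(Y\sqcup X)\big)$$
for some $X$ and $Y$. The second argument is supported over the closure of the Schubert cell of $u_I$ in a Grassmannian. The orbit of $u_J$ lies over a cell of larger dimension, so it misses this support, and the group is zero. \hfill$\square$

\subsection{Proof of Theorem 3.1}

Suppose first that $k\ne k'$, which includes the case of an odd number of negative crossings. The rank of $d$ on $V_+$ is $k$, while condition (iii) would force it to be $k'$. So $\cV(K)$ is empty. After reversing the orientation if necessary, $k'>k$, and Lemma 3.1 gives $\cE_{\tb(K)}(K)=0$.

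Now let $k=k'$, so that there are $\nu$ hard crossings. Define $\cG_t\in D(Y_k)$, supported on the closed substack of $\ep_t$-compatible pairs, as follows. Start with $\cG_0=\Delta_{\omega_{\ep_0}}$. At a positive crossing, convolve with the generator on the appropriate side; this preserves compatibility. At a negative crossing, restrict $\cG_{t-1}$ to the $\ep_t$-compatible pairs.

We construct inductively maps
$$\phi_t:X_t\to\Psi(\cG_t)\{-\textstyle\binom m2\}\qquad\mbox{with cone in }\cK^{k+1}_{\ep_t}.$$
Lemma 3.6(a) gives $\phi_0$.

{\sl Positive crossing.} By Lemma 3.3, $\cK^{k+1}_\ep$ is spanned by the images under $\Psi$ of all complexes on the $\ep$-compatible parts of the stacks $Y_l$ with $l>k$. It is therefore preserved by the convolution in question. Convolve $\phi_{t-1}$ to get $\phi_t$.

At a negative crossing there is a triangle $\cG'\to\cG_{t-1}\to\cG_t$. Here $\cG'$ is in the span of the $\Delta_\omega$ for which $\omega\in\Omega_{\ep_{t-1}}$ joins the two crossing strands. The complex $\cG_t$ is in the span of the $\Delta_\omega$ for the other $\omega\in\Omega_{\ep_{t-1}}$, and those also belong to $\Omega_{\ep_t}$.

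{\sl Easy crossing.} A $+$ moves above a $-$, so falling strands remain falling. Hence $\cK^{k+1}_{\ep_{t-1}}\subset\cK^{k+1}_{\ep_t}$, by Lemma 3.4(a). For each $\omega$ occurring in $\cG'$, the arrow joining the two strands is backward, and its strand is falling in $\ep_t$. So $\Psi(\cG')\in\cK^{k+1}_{\ep_t}$, by Lemma 3.4(b). Let $\phi_t$ be $\phi_{t-1}$ followed by the map induced by $\cG_{t-1}\to\cG_t$.

{\sl Hard crossing.} By Lemma 3.5, $C_{ij}$ takes $\cK^{k+1}_{\ep_{t-1}}$ into $\cK^{k+1}_{\ep_t}$, and it kills $\Psi(\cG')$. By the same lemma,
$$C_{ij}\Psi(\cG_{t-1})\cong C_{ij}\Psi(\cG_t)\cong\Psi(\cG_t).$$
Take $\phi_t=C_{ij}(\phi_{t-1})$. This completes the induction.

Put $\omega=\omega_{\ep_c}$. This point is open among the $\ep_c$-compatible pairs, being defined by condition (iii). The restriction of $\cG_c$ to it is pulled back from some $M\in D(B\T)$. By Lemma 3.6(b), $\E$ kills the cone of $\phi_c$, and it kills the contribution of all other points. Using Lemma 3.3 and then Lemma 3.6(a), we get
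$$\E(X_c)\cong\E\big(M\otimes T_{b(\omega)}\{-\textstyle\binom m2\}\big)\cong\E(M\otimes\delta)=H^*(B\T,M).$$

By base change, $M=f_!\Q$ for the variety of sequences $F(0),\dots,F(c)$ with $F(c)$ fixed and $F(0)$ of type $\omega_{\ep_0}$. This variety is $\cV(K^*)$, where $K^*$ is the front reflected in a vertical line, with its labels kept. The link $K^*$ is $K$ rotated about the $z$-axis and with its orientation reversed. So it has the same $n$, $\nu$, $\tb$ and $\HHH$, and we may exchange the roles of $K$ and $K^*$.

Lemma 3.1 now gives $H^i_{\T,c}(\cV(K))\cong\E^{i-\nu}(T_b)(-\nu)$, for a braid $b$ on $N=n+\nu$ strands with $e(b)-N=\tb(K)$. By Lemma 2.1, its weight $2p$ part is
$$E^{\,i-2p+\nu,\ p-\nu}(b)=\cE_{\tb(K)}^{\,i-2p-n,\ p-\nu}(K).\eqno\square$$

\section{Ungraded Rulings and the Kauffman Polynomial}

Let $K$ be a Legendrian link with components $K_1,\dots,K_\mu$. Add a copy of its front, shifted slightly in the $z$-direction and oriented oppositely. Then insert, along each component, two consecutive crossings between the two copies. Call these crossings a {\sl clasp}, and call the result $DK$.

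Topologically, $DK$ is the oriented boundary of annuli along the $K_i$ with framings $\tb(K_i)+1$. Each crossing of $K$ becomes two positive and two negative crossings. Each cusp becomes two cusps and one positive crossing. So the front of $DK$ is plat, with $2n$ left cusps, $\nu=c+\mu$, and $\tb(DK)=-2\mu$.

\begin{theorem}
For any Legendrian link $K$, the bigraded space $\cE_{-2\mu}(DK)$ has an involution $\iota$ such that, with $z=q-q^{-1}$,
$$\sum_{h,p}(-1)^hq^p\,{\rm tr}\big(\iota\,|\,\cE_{-2\mu}^{h,p}(DK)\big)=q^{-\mu}z^{-1}R_K(z)=q^{-\mu}z^{-1}B_K(z)$$
as Laurent series in $q$.
\end{theorem}

\paragraph{Proof.} Away from the crossings and cusps of $K$, its $i$-th strand gives the adjacent strands $+_i$ and $-_i$ of $DK$. For a point of $\cV(DK)$, the spaces $F_i=F_i^+\oplus F_i^-$ are subcomplexes. Each $F_i/F_{i-1}$ is two-dimensional, so it is either exact or has zero differential. At a clasp the differential is zero, by compatibility with both orders of the two strands.

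This property propagates along $K$. At a crossing of $K$, the old and the new $F_i$ give complementary subcomplexes of $F_{i+1}/F_{i-1}$, so the two graded pieces are exchanged. At a cusp the two graded pieces together form an exact complex, so one is exact if and only if the other is. Hence $dF_i\subset F_{i-1}$ everywhere. This fixes the new flag at the crossing next to each left cusp. At the crossing next to each right cusp it leaves a free affine line.

So $\cV(DK)$ is an equivariant bundle of $n$-dimensional affine spaces over the following variety $\mathcal W$. Take bases $v_1^\pm,\dots,v_{2n}^\pm$ of $V_\pm$ with $dv_{2l}^\pm=v_{2l-1}^\mp$. A point of $\mathcal W$ is a sequence of pairs of flags, starting at the coordinate pair, such that

(i) $dF_i\subset F_{i-1}$ throughout;

(ii) at a crossing of the strands $i$ and $i+1$ of $K$, both $F_i^+$ and $F_i^-$ change, and nothing else does;

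(iii) at the end, $d$ maps each $F_{2l}/F_{2l-1}$ isomorphically onto $F_{2l-1}/F_{2l-2}$.

\noindent The intermediate conditions at the four crossings of $DK$ follow from these, because the old and new $F_i$ span $F_{i+1}$, so that $dF_{i+1}\subset F_{i-1}$.

Exchanging $v_i^+$ with $v_i^-$ is an involution of $\mathcal W$. It normalizes $\T=(\C^*)^{2n}$, swapping the factors in pairs. By Theorem 3.1 it gives an involution of $\cE_{-2\mu}(DK)$.

To compute the trace, stratify $\mathcal W$ by the sequence of directed matchings. Only invariant strata contribute. An invariant matching is the double of a pairing of the strands of $K$. At a crossing, the two paired-off strands involved give four distinct arrows, and the changes of $F^+$ and $F^-$ take place in different direct summands of $V$. Each follows the rule in Section 2.1. So the invariant strata correspond to the ungraded normal rulings $\rho$ of $K$.

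Such a stratum is an iterated fibration with fibres $Z\times Z$, whose factors are swapped. Here $Z$ is $\C^*$ at a switch, $\C$ at a return, and a point at a departure. The monodromy on cohomology is trivial, since each fibration is pulled back from a point of $Y_{n}$ with connected stabilizer. Give weight $2p$ the monomial $q^p$. The graded trace of the swap on $H_c^*(Z\times Z)$ is then $q^2-1$, $q^2$ and $1$ in the three cases.

There are as many returns as departures, since no arcs are interlaced at either end. So $\rho$ has $(c-s(\rho))/2$ returns, and the graded trace on $H_c^*(\mathcal W)$ is
$$\sum_\rho(q^2-1)^{s(\rho)}q^{c-s(\rho)}=q^cz^{n-1}R_K(z).$$
The group $H^*(B\T)$ contributes the factor $(1-q^2)^{-n}=(-qz)^{-n}$, the affine bundle contributes $q^n$, and the regrading in Theorem 3.1 contributes $q^{-c-\mu}$. The product is $(-1)^nq^{-\mu}z^{-1}R_K(z)$. Let $\iota$ be $(-1)^n$ times our involution. The last equality in the theorem is (\ref{ru}). \hfill$\square$

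\section{Corollaries}

Taking Euler characteristics in Theorem 3.1, and counting with the ruling stratification as in \cite{HR}, gives back $OR_K=Q_K$. The following statements are not visible at that level.

\begin{corollary}
For an oriented Legendrian link, the estimate $\tb(K)\le-\deg_a\HHH(K)-1$ is sharp if and only if $K$ has an oriented ruling. In that case the estimates given by $P_K$ and $F_K$ are sharp too.
\end{corollary}

\paragraph{Proof.} Sharpness means $\cE_{\tb(K)}(K)\ne0$. By Theorem 3.1 this holds exactly when $\cV(K)$ is nonempty, that is, when there is an oriented ruling. Then apply (\ref{ru}). \hfill$\square$

\begin{corollary}
If $\deg_a\HHH(L)$ exceeds either $\deg_aP_L$ or $\deg_aF_L$, then every Legendrian representative $K$ of $L$ satisfies $\tb(K)\le-\deg_a\HHH(L)-2$.
\end{corollary}

\begin{corollary}
For a Legendrian knot,
$$\gr^W_{2p}H^i_c(\cV'(K))\cong\bar\cE_{\tb(K)}^{\,i-2p-1,\ p-\nu}(K).$$
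Hence, up to a shift $\{\cdot\}$, the weight-graded Betti numbers of the 2-graded augmentation variety depend only on the smooth knot type and $\tb(K)$.
\end{corollary}

\paragraph{Proof.} Since $\cV=\cV'\times\T/\C^*$, we have $H^*_{\T,c}(\cV)=H^*_c(\cV')[1-n]\otimes H^*(B\C^*)$. Cancel the polynomial factor in Theorem 3.1. \hfill$\square$

\medskip
The HOMFLY polynomial always bounds the rank of the homology from below. In the degree $-\tb-1$ it also bounds it from above.

\begin{corollary}
For a Legendrian knot, $\dim\bar\cE_{\tb(K)}(K)\le Q_K(2)$.
\end{corollary}

\paragraph{Proof.} The stratum of an oriented ruling $\rho$ has total compactly supported Betti number at most $2^{s(\rho)}$. Therefore
$$2^{n-1}\dim H_c^*(\cV')=\dim H^*_c(\cV)\le\sum_\rho2^{s(\rho)}=2^{n-1}Q_K(2).\eqno\square$$

\begin{corollary}
The coefficient of $q^p$ in $q^{-\mu}z^{-1}B_K(z)$, at $z=q-q^{-1}$, is at most $\sum_h\dim\cE^{h,p}_{-2\mu}(DK)$ in absolute value, and has the same parity.
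\end{corollary}

\begin{thebibliography}{CGGS}
\bibitem[BBM]{BBM} A. Beilinson, R. Bezrukavnikov, I. Mirkovi\'c, Tilting exercises, Mosc. Math. J. 4 (2004).
\bibitem[BFO]{BFO} R. Bezrukavnikov, M. Finkelberg, V. Ostrik, Character $D$-modules via Drinfeld center of Harish-Chandra bimodules, Invent. Math. 188 (2012).
\bibitem[BT]{BT} R. Bezrukavnikov, K. Tolmachov, Monodromic model for Khovanov--Rozansky homology, arXiv:2008.11379.
\bibitem[BER]{BER} E. Bodish, B. Elias, D. Rose, Spin link homology, arXiv:2407.00189.
\bibitem[BM]{BM} W. Borho, R. MacPherson, Partial resolutions of nilpotent varieties, Ast\'erisque 101--102 (1983).
\bibitem[CGGS]{CGGS} R. Casals, E. Gorsky, M. Gorsky, J. Simental, Positroid links and braid varieties, arXiv:2105.13948.
\bibitem[FT]{FT} D. Fuchs, S. Tabachnikov, Invariants of Legendrian and transverse knots in the standard contact space, Topology 36 (1997).
\bibitem[GL]{GL} P. Galashin, T. Lam, Positroids, knots, and $q,t$-Catalan numbers, arXiv:2012.09745.
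\bibitem[GHMN]{GHMN} E. Gorsky, M. Hogancamp, A. Mellit, K. Nakagane, Serre duality for Khovanov--Rozansky homology, Selecta Math. 25 (2019).
\bibitem[Ha]{Ha} F. Haiden, Flags and tangles, Quantum Topol. 12 (2021).
\bibitem[HR]{HR} M. Henry, D. Rutherford, Ruling polynomials and augmentations over finite fields, arXiv:1308.4662.
\bibitem[Kh]{Kh} M. Khovanov, Triply-graded link homology and Hochschild homology of Soergel bimodules, Internat. J. Math. 18 (2007).
\bibitem[KR]{KR} M. Khovanov, L. Rozansky, Matrix factorizations and link homology II, Geom. Topol. 12 (2008).
\bibitem[LaR]{LaR} M. Lavrov, D. Rutherford, Generalized normal rulings and invariants of Legendrian solid torus links, Pacific J. Math. 258 (2012).
\bibitem[LeR]{LeR} C. Leverson, D. Rutherford, Satellite ruling polynomials, DGA representations, and the colored HOMFLY-PT polynomial, arXiv:1802.10531.
\bibitem[MR]{MR} J. Murray, D. Rutherford, Legendrian DGA representations and the colored Kauffman polynomial, SIGMA 16 (2020).
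\bibitem[Ng]{Ng} L. Ng, Computable Legendrian invariants, Topology 42 (2003).
\bibitem[Ra]{Ra} J. Rasmussen, Some differentials on Khovanov--Rozansky homology, Geom. Topol. 19 (2015).
\bibitem[Rud]{Rud} L. Rudolph, A congruence between link polynomials, Math. Proc. Cambridge Philos. Soc. 107 (1990).
\bibitem[Ru]{Ru} D. Rutherford, Thurston--Bennequin number, Kauffman polynomial, and ruling invariants of a Legendrian link: the Fuchs conjecture and beyond, Int. Math. Res. Not. (2006), Art. ID 78591.
\bibitem[STZ]{STZ} V. Shende, D. Treumann, E. Zaslow, Legendrian knots and constructible sheaves, arXiv:1402.0490.
\bibitem[So]{So} W. Soergel, Langlands' philosophy and Koszul duality, in Algebra---Representation Theory, Kluwer, 2001.
\bibitem[Su]{Su} T. Su, A Hodge-theoretic study of augmentation varieties associated to Legendrian knots/tangles, Ph.D. thesis, Berkeley, 2018.
\bibitem[Tr]{Tr} M.-T. Trinh, From the Hecke category to the unipotent locus, arXiv:2106.07444.
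\bibitem[Tu]{Tu} S. Tubach, Mixed Hodge modules on stacks, arXiv:2407.02256.
\bibitem[WW]{WW} B. Webster, G. Williamson, A geometric construction of colored HOMFLYPT homology, Geom. Topol. 21 (2017).
\bibitem[Wu]{Wu} H. Wu, Braids, transversal links and the Khovanov--Rozansky theory, Trans. Amer. Math. Soc. 360 (2008).
\end{thebibliography}

\end{document}
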